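\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}
\title[A sharp form of the Mordell--Lang theorem]{A sharp form of the Mordell--Lang theorem and greatest common divisors on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{Def}{Definition}
\numberwithin{Def}{section}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Pro}[Def]{Proposition}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\begin{document}

\begin{abstract}
Let $X$ be a subvariety of an abelian variety $A$ over $\Qb$ and $\Gamma$ a subgroup of finite rank. We show that Zhang's lower bound for the heights of points on the translates $X-\gamma$ holds, up to $\varepsilon$, outside one exceptional set for all $\gamma\in\Gamma$. If $A$ has Picard number one, or if $X$ is a curve in its Jacobian, this gives the optimal constant in the Mordell--Lang theorem: the squared cosine of the angle between $\Gamma$ and the points of $X$ has upper limit exactly $\dim X/\dim A$. The result follows from a semistability theorem for the fibres of coherent sheaves at the points of $\Gamma$. The same theorem proves the bound for greatest common divisors predicted by Silverman, and Vojta's conjecture for all varieties birational to an abelian variety.
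\end{abstract}
\maketitle

\section{Introduction}
In 1984 Faltings \cite{Fal84} estimated the mean of the Arakelov--Green function over the pairs of $n$ points on a Riemann surface. Elkies \cite[VI, \S5]{Lan88} found the order $(\log n)/n$, and Wilms \cite{Wil23} gave a second proof with explicit constants, with a view to the Bogomolov conjecture. Together with the Hodge index theorem, such an estimate limits the number of points of small N\'eron--Tate height on any translate of a curve $X$ in its Jacobian. This was carried out uniformly by Looper, Silverman and Wilms \cite{LSW21} over function fields and by Yu, Yuan and Zhou \cite{YYZ26} over number fields, see also \cite{Wil26}.

The exceptional points depend on the translate, since every $x\in X$ is exceptional for $X-x$. To find one finite exceptional set for all translates by a finitely generated group is therefore at least as hard as the Mordell conjecture. We show that such a set exists, with no loss in the constant, and we prove the corresponding statement in every dimension.

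Let $A$ be an abelian variety of dimension $g$ over $\Qb$ with a symmetric ample line bundle $L$. We write $\hh$ for the N\'eron--Tate height and $|x|=\hh(x)^{1/2}$. A subvariety $X\subseteq A$ of dimension $d$ has the normalized canonical height
$$\hh(X)=\frac{\overline{L}^{d+1}\cdot X}{(d+1)\,L^d\cdot X}.$$
By Zhang \cite{Zha95}, the points of $X$ of height at most $\hh(X)-\varepsilon$ are not Zariski dense. Throughout, $\Gamma\subseteq A(\Qb)$ is a subgroup of finite rank. Our first result is the following.

\begin{Thm}\label{thm_translates}
For every subvariety $X\subseteq A$ and every $\varepsilon>0$ there is a closed subset $Z\subsetneq X$ such that
$$\hh(x-\gamma)\ge \hh(X-\gamma)-\varepsilon\bigl(1+\hh(\gamma)\bigr)$$
for all $x\in (X\setminus Z)(\Qb)$ and all $\gamma\in\Gamma$.
\end{Thm}

For example, let $X$ be a curve of genus $g\ge2$ over a number field $K$, embedded in its Jacobian by a class $\xi$ with $(2g-2)\xi=\omega$, and let $L$ be the theta bundle. Then $Z$ is finite, and by \cite{Zha93}, see also \cite{dJ18}, we have
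$$\hh(X-\gamma)=\frac{\omega_a^2}{8(g-1)[K:\mathbb{Q}]}+\Bigl(1-\frac1g\Bigr)\hh(\gamma).$$

The Mordell--Lang theorem of Faltings \cite{Fal91,Fal94} describes $X\cap\Gamma$. It was extended to thin tubes around $\Gamma$ by Poonen \cite{Poo99} and Zhang \cite{Zha00}, and the Vojta inequality in the form of R\'emond \cite{Rem00} reaches narrow cones around $\Gamma$. Theorem \ref{thm_translates} determines how wide the cone can be. We write $\angle(x,\Gamma)$ for the angle between $x$ and the subspace $\Gamma\otimes\mathbb{R}$ of $A(\Qb)\otimes\mathbb{R}$.

\begin{Cor}\label{cor_angle}
Let $X\subseteq A$ be a subvariety of dimension $d\ge1$ and let $\Gamma$ have positive rank. Assume that $A$ has Picard number one, or that $X$ is a curve in its canonically polarized Jacobian. Then
$$\limsup_{x\in X(\Qb),\ \hh(x)\to\infty}\cos^2\angle(x,\Gamma)=\frac{d}{g}.$$
\end{Cor}

No bound on the degree of $x$ is imposed. For points of bounded degree on a curve, the upper bound is closely related to Vojta's inequality for arithmetic discriminants \cite{Voj92}, which is the nearest earlier result with a sharp constant that we know.

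We deduce Theorem \ref{thm_translates} from a statement about sheaves. For $N\in\NS(A)_{\mathbb{Q}}$ let $q_N$ be the quadratic part of the height attached to $N$. A point $\gamma$ then defines a numerical curve class $N\mapsto q_N(\gamma)$. For a torsion-free coherent sheaf $\mathcal{E}\ne0$ on $A$ we set
$$\mu^{\min}_\gamma(\mathcal{E})=\inf_{\mathcal{Q}}\frac{q_{\det\mathcal{Q}}(\gamma)}{\rk\mathcal{Q}},$$
where $\mathcal{Q}$ runs over the non-zero torsion-free quotients of $\mathcal{E}$. The points of $\mathbb{P}(\mathcal{E})=\operatorname{Proj}\operatorname{Sym}\mathcal{E}$ above $\gamma$ are the quotient lines of the fibre of $\mathcal{E}$ at $\gamma$. The next theorem says that, for $\gamma\in\Gamma$, this fibre is essentially no more unstable than $\mathcal{E}$ itself.

\begin{Thm}\label{thm_sheaves}
Let $h_{\mathcal{O}(1)}$ be a Weil height for $\mathcal{O}(1)$ on $\mathbb{P}(\mathcal{E})$ and let $\varepsilon>0$. There are a closed subset $Z\subsetneq A$ and a constant $c$ such that
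$$h_{\mathcal{O}(1)}(y)\ge\mu^{\min}_\gamma(\mathcal{E})-\varepsilon\hh(\gamma)-c$$
for all $\gamma\in\Gamma\setminus Z$ and all $y\in\mathbb{P}(\mathcal{E})(\Qb)$ above $\gamma$.
\end{Thm}

The case of an ideal sheaf is of independent interest. For a closed subscheme $V\subseteq A$ let $h_V$ be a Weil height for the exceptional divisor of the blow-up of $V$. This is the generalized logarithmic greatest common divisor of Silverman \cite{Sil05}.

\begin{Cor}\label{cor_gcd}
Let $\varepsilon>0$.
\begin{enumerate}
\item[(i)] If $V\subseteq A$ has codimension at least two, then $h_V(\gamma)\le\varepsilon\hh(\gamma)+O(1)$ for all $\gamma\in\Gamma$ outside a proper closed subset of $A$.
\item[(ii)] Let $E_1,E_2$ be elliptic curves over $\mathbb{Q}$ in Weierstrass form, and let $(P,Q)\in E_1(\mathbb{Q})\times E_2(\mathbb{Q})$ generate a Zariski dense subgroup of $E_1\times E_2$. For all large $n$ the denominators of $x(nP)$ and $x(nQ)$ have greatest common divisor at most $\exp(\varepsilon n^2)$.
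\item[(iii)] Let $W$ be a smooth projective variety over a number field $K$ which is geometrically birational to an abelian variety. Let $D$ be an effective divisor, $H$ an ample line bundle and $S$ a finite set of places. Then Vojta's inequality
$$m_{D,S}(y)+h_{K_W}(y)\le\varepsilon h_H(y)+O(1)$$
holds for all $y\in W(K)$ outside a proper closed subset.
\end{enumerate}
\end{Cor}

For tori, results of this kind go back to Bugeaud, Corvaja and Zannier \cite{BCZ03} and were proved in general by Levin \cite{Lev19}, using the subspace theorem. Silverman \cite{Sil05} derived the elliptic analogue from Vojta's conjecture. McKinnon \cite{McK03} treated blow-ups of the square of an elliptic curve of rank one, and Gao \cite{Gao26} has recently studied the function field case. We know of no earlier unconditional proof of Corollary \ref{cor_gcd} over number fields.

Our proof uses the method of Vojta \cite{Voj91} and Faltings \cite{Fal91}, which compares $m$ nearly parallel points of $\Gamma$ of very different heights. The general versions of R\'emond \cite{Rem05} and Dill \cite{Dil20} require a nef line bundle on an $m$-fold product. The line bundles needed here are not nef, and the new observation is that they are big when $m$ is large. Indeed, their curvature in the critical directions is a sum of $m$ independent random hermitian forms with positive mean. The law of large numbers and Demailly's holomorphic Morse inequalities \cite{Dem85} then give sections. These two tools were combined by Demailly \cite{Dem11} for jet differentials, and the law of large numbers also underlies the work of Faltings and W\"ustholz \cite{FW94}. We replace the usual induction over product subvarieties by working over a field of numbers of negligible height, in the spirit of \cite{RR75} and \cite{Voj96}. Like all results obtained by this method, ours are ineffective. We also give no bound for the degrees of the exceptional sets.

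\subsection*{Outline}
Section \ref{sec_heights} collects the required facts on heights and slopes and introduces the field of negligible numbers. In Section \ref{sec_morse} we bound volumes from below by Morse integrals. Section \ref{sec_vojta} contains a Vojta inequality for big line bundles. The results stated above are proved in Section \ref{sec_proofs}.

\section{Heights and slopes}\label{sec_heights}
In this section we fix notation and state the known results that we use. Varieties are integral, and we write tensor products of line bundles additively. Replacing $L$ by a multiple and $\Gamma$ by its division group, we may assume that $L$ is very ample and that $\Gamma$ is divisible and contains all torsion points. A sequence of points on a variety is \emph{generic} if each proper closed subset contains only finitely many of its terms.

\subsection*{Heights of fibres}
Let $f\colon Y\to X$ be a surjective morphism of projective varieties of relative dimension $e$, where $X$ is a translate of an abelian variety $B$. For an $f$-ample line bundle $H$ of degree $\deg_fH$ on the general fibre we set
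$$c(Y,H)=\frac{f_*(H^{e+1})}{(e+1)\deg_fH}\in\NS(B)_{\mathbb{Q}}.$$
We have $c(Y,lH+f^*N)=l\,c(Y,H)+N$ for $l\ge1$. Since $f$ is flat outside a subset of codimension two in $X$, the Knudsen--Mumford expansion \cite{KM76} gives
\begin{align}\label{equ_km}
c(Y,H)=\lim_{k\to\infty}\frac{c_1(f_*(kH))}{k\rk f_*(kH)}.
\end{align}

Now let $X\subseteq A$ be any subvariety. Consider the second projection $X\times A\to A$, and let $D_X$ be the pullback of $L$ under $(x,\gamma)\mapsto x-\gamma$. We set $N_X=c(X\times A,D_X)$. The canonical height of $X-\gamma$ differs by a bounded amount from the normalized height of its Chow form, and the latter is a Weil height of $\gamma$ for a line bundle of class $N_X$, see \cite{Zha95} and \cite[Section 1]{Zha96}. Hence
\begin{align}\label{equ_translate}
\hh(X-\gamma)=q_{N_X}(\gamma)+O(1+|\gamma|).
\end{align}
Zhang's theorem on successive minima \cite[Theorem 1.10]{Zha95} implies
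\begin{align}\label{equ_zhang}
\inf_{x\in X(\Qb)}\hh(x)\le\hh(X)\le\sup_{Z\subsetneq X}\ \inf_{x\in(X\setminus Z)(\Qb)}\hh(x)<\infty,
\end{align}
where $Z$ runs over the proper closed subsets.

\subsection*{Slopes}
Let $X$ be a smooth complex projective variety and $\alpha$ a \emph{movable class}, that is, a linear form on $\NS(X)_{\mathbb{R}}$ which is non-negative on effective divisors. We set $\mu_\alpha(\mathcal{E})=\alpha(\det\mathcal{E})/\rk\mathcal{E}$. By \cite[Section 2]{GKP16}, every torsion-free sheaf $\mathcal{E}\neq0$ has a unique Harder--Narasimhan filtration. Its last quotient has the smallest slope $\mu^{\min}_\alpha(\mathcal{E})$ among all non-zero torsion-free quotients. Its first step $\mathcal{E}'$ satisfies $\mu_\alpha^{\min}(\mathcal{E}')\ge\mu_\alpha(\mathcal{E})$. The tensor product theorem \cite[Theorem 4.2]{GKP16}, applied to the dual of $\mathcal{E}$, shows that
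\begin{align}\label{equ_tensor}
\mu_\alpha(\mathcal{Q})\ge k\,\mu_\alpha^{\min}(\mathcal{E})
\end{align}
for every non-zero torsion-free quotient $\mathcal{Q}$ of $\mathcal{E}^{\otimes k}$. If $X$, $\mathcal{E}$ and a basis of $\NS(X)_{\mathbb{Q}}$ are defined over a subfield $k_0\subseteq\mathbb{C}$, then the filtration is invariant under $\operatorname{Aut}(\mathbb{C}/k_0)$ by uniqueness. It is therefore defined over $k_0$.

\subsection*{Negligible numbers}
Fix a sequence of positive real numbers $h_n\to\infty$ and a non-principal ultrafilter on $\mathbb{N}$. From now on, limits in $n$ and the words ``almost all $n$'' refer to this ultrafilter. Let ${}^*\Qb$ be the ultrapower of $\Qb$, let $h$ be the Weil height, and set
$$F=\{(a_n)\in{}^*\Qb\mid\lim h(a_n)/h_n=0\}.$$
By the standard height estimates for sums, products and roots of polynomials, $F$ is an algebraically closed field containing $\Qb$. It has at most the cardinality of $\mathbb{C}$, and we fix an embedding $F\subseteq\mathbb{C}$.

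Let $W\subseteq\mathbb{P}^N$ be a projective variety over $\Qb$. A sequence $y_n\in W(\Qb)$ defines a point $y\in W({}^*\Qb)$, which lies in $W(F)$ if and only if $\lim h(y_n)/h_n=0$. The \emph{locus} of the sequence is the smallest subvariety $Y\subseteq W_F$ with $y\in Y({}^*\Qb)$.

\subsection*{The product theorem}
Let $G\neq0$ be a multihomogeneous form on $(\mathbb{P}^u)^m$ over $\Qb$ of degrees $\delta_1,\dots,\delta_m$, and let $h(G)$ be the height of its vector of coefficients. The \emph{index} of $G$ at a point $x$ is the minimum of $\sum_i|\beta_i|/\delta_i$ over the multi-indices $\beta=(\beta_1,\dots,\beta_m)$ occurring in the Taylor expansion of $G$ at $x$.

\begin{Thm}[Faltings]\label{thm_product}
For $m\ge2$, $u\ge1$ and $\sigma>0$ there is a constant $c_*=c_*(m,u,\sigma)$ with the following property. Suppose that $\delta_i/\delta_{i+1}\ge c_*$ for all $i<m$ and that $G$ has index at least $\sigma$ at $(x_1,\dots,x_m)$. Then there are an $i$ and a form $G_0\ne0$ on $\mathbb{P}^u$ of degree at most $c_*$ with
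$$G_0(x_i)=0\qquad\text{and}\qquad \delta_ih(G_0)\le c_*\bigl(h(G)+\delta_1+\dots+\delta_m\bigr).$$
\end{Thm}
This follows from \cite[Theorems 3.1 and 3.3]{Fal91}, and explicitly from the corollary to \cite[Theorems 1 and 2]{Eve95}. These give a proper product subvariety through the point whose factors satisfy such bounds, and $G_0$ is obtained from the Chow form of a proper factor.

\section{Morse integrals}\label{sec_morse}
In this section we work over $\mathbb{C}$ and construct the big line bundles used in the proof. Let $f\colon W\to A$ be a morphism from a projective variety and $M$ a line bundle on $W$. For integers $m\ge2$ and $C\ge1$ and a tuple $a=(a_1,\dots,a_m)$ of positive integers we define the line bundle
\begin{align}\label{equ_Ma}
\mathcal{M}_a=\sum_{i=1}^m a_i^2M_i+C\sum_{i<j}(a_if_i-a_jf_j)^*L
\end{align}
on $W^m$, where an index $i$ denotes the pullback from the $i$-th factor.

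We equip $L$ with a metric whose curvature $\theta$ is translation-invariant, and $M$ with a smooth metric. If $W$ is singular, smooth means locally induced from an ambient manifold. Let $\Omega_a$ be the curvature form of $\mathcal{M}_a$, and write $\Omega=\Omega_{(1,\dots,1)}$. For subvarieties $Y_1,\dots,Y_m\subseteq W$ of dimension $u$ we set
$$I(Y_1,\dots,Y_m)=\int\Omega^{mu},$$
where the integral is taken over the smooth points of $\prod_iY_i$ at which $\Omega$ has at most one negative eigenvalue. For a hermitian matrix $Q$ let $\Phi(Q)=\det Q$ if $Q$ has at most one negative eigenvalue, and $\Phi(Q)=0$ otherwise. The function $\Phi$ is continuous, and it gives the integrand in local coordinates.

\begin{Lem}\label{lem_volume}
For all $a$ we have
$$\vol\Bigl(\prod_iY_i,\mathcal{M}_a\Bigr)\ge I(Y_1,\dots,Y_m)\prod_ia_i^{2u}.$$
\end{Lem}
\begin{proof}
The volume does not change on passing to a resolution of singularities \cite[Proposition 2.2.43]{Laz04}. By the holomorphic Morse inequalities \cite{Dem85}, it is at least the integral of $\Omega_a^{mu}$ over the set where $\Omega_a$ has at most one negative eigenvalue. As $\theta$ is translation-invariant, the hermitian forms satisfy
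$$\Omega_a(\xi_1,\dots,\xi_m)=\Omega(a_1\xi_1,\dots,a_m\xi_m)$$
at every point. So they have the same signature, and $\Omega_a^{mu}=\prod_ia_i^{2u}\cdot\Omega^{mu}$.
\end{proof}

\begin{Def}
We call $M$ \emph{positive on average} on a subvariety $Y\subseteq W$ if $I(Y,\dots,Y)>0$ for some choice of $m$, $C$ and the metric on $M$.
\end{Def}

The first example is the one behind Faltings' theorem.

\begin{Lem}\label{lem_stabilizer}
Let $W=A$ and $f=\operatorname{id}$. If $Y\subseteq A$ has dimension $u\ge1$ and finite stabilizer, then $-L$ is positive on average on $Y$.
\end{Lem}
\begin{proof}
The form $\psi=\sum_{i<j}(f_i-f_j)^*\theta$ is semipositive. Its kernel at a smooth point $(y_i)$ of $Y^m$ is isomorphic to $\bigcap_iT_{y_i}Y\subseteq\operatorname{Lie}A$. A vector lying in all tangent spaces of $Y$ is tangent to the stabilizer, hence zero. Thus, for $m$ large, $\psi$ is positive at some point. As $C\to\infty$ we get $C^{-mu}I(Y,\dots,Y)\to\int_{Y^m}\psi^{mu}>0$.
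\end{proof}

For the second example, suppose that $f(Y)$ is a translate of an abelian subvariety $B$ of dimension $r\ge1$, and write $\dim Y=e+r$. Let $H$ be $f$-ample with a semipositive curvature form $\omega$ which is positive on the kernel of $df$. Let $Y^\circ\subseteq Y$ be the dense open set where $Y$ is smooth and $Y\to f(Y)$ is a submersion. For $y\in Y^\circ$ we define a semipositive hermitian form on $\operatorname{Lie}B$ by
$$S(y)(\xi)=\min\{\omega(\xi')\mid\xi'\in T_yY,\ df(\xi')=\xi\}.$$
The splitting of $T_yY$ into $\ker df$ and its $\omega$-orthogonal complement identifies $\omega$ with $\omega|_{\ker df}\oplus S(y)$. We identify hermitian forms on $\operatorname{Lie}B$ with invariant $(1,1)$-forms on $B$, and with matrices by means of $\theta$.

Let $\mathbb{E}$ denote the expectation for the probability measure on $Y^\circ$ proportional to $\omega^e\wedge f^*\theta^r$. For an invariant $(r-j,r-j)$-form $\varphi$ on $B$ we have
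$$\omega^{e+j}\wedge f^*\varphi=\binom{e+j}{j}\frac{S^j\wedge\varphi}{\theta^r}\cdot\omega^e\wedge f^*\theta^r.$$
The left-hand side is smooth on a resolution of $Y$. Hence all wedge powers $S^j$ are integrable, and the case $j=1$ gives
\begin{align}\label{equ_mean}
\mathbb{E}[S]=c(Y,H).
\end{align}

\begin{Pro}\label{pro_average}
In this situation let $N\in\operatorname{Pic}(A)_{\mathbb{Q}}$ be such that $c(Y,H)-N|_B$ is ample. Then a positive multiple of $H-f^*N$ is positive on average on $Y$.
\end{Pro}
\begin{proof}
After multiplying $H$ and $N$ by the same integer, we may assume that $N$ is a line bundle. We take the form $\omega-f^*N$ on $M=H-f^*N$, where $N$ also denotes the invariant form in its class. At a point $(y_i)\in(Y^\circ)^m$ the form $\Omega$ is the direct sum of the positive forms $\omega|_{\ker df}$ and of the form
$$Q(\xi_1,\dots,\xi_m)=\sum_i\bigl(S(y_i)-N\bigr)(\xi_i)+C\sum_{i<j}\theta(\xi_i-\xi_j)$$
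on $(\operatorname{Lie}B)^m$. So $I(Y,\dots,Y)$ is a positive multiple of $\mathbb{E}[\Phi(Q)]$, where $y_1,\dots,y_m$ are independent. We set $\overline{S}_m=\frac1m\sum_iS(y_i)$.

First we fix $m$ and let $C\to\infty$. The form $\sum_{i<j}\theta(\xi_i-\xi_j)$ has the diagonal as its kernel, and it is $m$ times the standard form on the orthogonal complement. If we rescale this complement by $(Cm)^{-1/2}$, then $Q$ converges to $(\overline{S}_m-N)\oplus\operatorname{id}$. By the continuity of $\Phi$,
$$(Cm)^{-r(m-1)}\Phi(Q)\longrightarrow\Phi(\overline{S}_m-N)$$
pointwise. Moreover, $\det Q$ is a polynomial in $C$ of degree at most $r(m-1)$. Its coefficients are integrable, as they are densities of smooth top forms on a resolution of $Y^m$. By dominated convergence, it suffices to find an $m$ with $\mathbb{E}[\Phi(\overline{S}_m-N)]>0$.

Write $S_0=c(Y,H)$. By (\ref{equ_mean}) and the strong law of large numbers, $\overline{S}_m\to S_0$ almost surely. Choose $c\ge1$ with $-c\theta\le N\le c\theta$. Then
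\begin{align}\label{equ_majorant}
|\Phi(\overline{S}_m-N)|\le c^r\det(\theta+\overline{S}_m).
\end{align}
We expand $(\theta+\overline{S}_m)^r=m^{-r}\bigl(\sum_i(\theta+S(y_i))\bigr)^r$ into $m^r$ wedge products. By independence and the integrability of all $S^j$, their expectations lie in a finite set independent of $m$. All but $O(m^{r-1})$ of the products have distinct indices, and these have expectation $(\theta+S_0)^r$. Hence
$$\mathbb{E}[\det(\theta+\overline{S}_m)]\longrightarrow\det(\theta+S_0).$$
So the majorants in (\ref{equ_majorant}) converge almost surely, and their expectations converge to the expectation of the limit. The generalized dominated convergence theorem gives
$$\mathbb{E}[\Phi(\overline{S}_m-N)]\longrightarrow\det(S_0-N)>0.\qedhere$$
\end{proof}

\section{A Vojta inequality for big line bundles}\label{sec_vojta}
In this section we turn positivity on average into an inequality of heights. We return to $\Qb$ and keep the sequence $h_n$ and the field $F$ of Section \ref{sec_heights}.

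\begin{Pro}\label{pro_vojta}
Let $f\colon W\to A$ be a morphism from a projective variety. Let $y_n\in W(\Qb)$ satisfy $f(y_n)\in\Gamma$ and $\lim h(y_n)/h_n<\infty$, and assume that the locus $Y$ of this sequence has dimension $u\ge1$. If a line bundle $M$ on $W$ is positive on average on $Y_{\mathbb{C}}$, then
$$\lim h_M(y_n)/h_n\ge0.$$
\end{Pro}

The argument follows the pattern of \cite{Fal91}. Sums $\sum_v$ over the places of a number field $K$ are weighted by $[K_v:\mathbb{Q}_v]/[K:\mathbb{Q}]$, and $\mathbb{C}_v$ is the completed algebraic closure of $K_v$. We need the following form of the implicit function theorem.

\begin{Lem}\label{lem_polydisc}
Let $U\to\mathbb{A}^u\times T$ be an \'etale morphism of affine varieties over a number field, $\phi_0,\dots,\phi_N$ regular functions on $U$, and $h_U$ the height given by a closed embedding of $U$ in an affine space. There is a constant $c$ with the following property. For every point $w\in U(K)$ over a number field $K$, with image $(x,t)$, there are radii $0<r_v\le1$ with
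$$\sum_v\log(1/r_v)\le c\,(1+h_U(w))$$
such that $U_t\to\mathbb{A}^u$ has an analytic section through $w$ on the open polydisc of radius $r_v$ around $x$ in $\mathbb{C}_v^u$, along which $|\phi_j-\phi_j(w)|_v<1$ for all $j$.
\end{Lem}
\begin{proof}
We present $U$ in $\mathbb{A}^{u+l}\times T$ by $l$ equations whose Jacobian matrix in the last $l$ variables is invertible on $U$. In coordinates $(\xi,\eta)$ centred at $w$, the equations of $U_t$ take the form $\eta=\Psi(\xi,\eta)$, where $\Psi$ is a polynomial map with $\Psi(0,0)=0$ and $\partial_\eta\Psi(0,0)=0$. The coefficients of $\Psi$ and of the polynomials $\phi_j-\phi_j(w)$ are the values at $w$ of finitely many fixed regular functions on $U$. Let $\Lambda_v$ be the maximum of $1$ and the absolute values of these coefficients, multiplied by a large fixed constant if $v$ is archimedean. Then $\sum_v\log\Lambda_v=O(1+h_U(w))$. For $|\xi|_v<\Lambda_v^{-2}$ the iteration $\eta\mapsto\Psi(\xi,\eta)$, started at $0$, is contracting. It converges to an analytic solution with $|\eta|_v<\Lambda_v^{-1}$. So we can take $r_v=\Lambda_v^{-2}$.
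\end{proof}

\begin{proof}[Proof of Proposition \ref{pro_vojta}]
Suppose that $\lim h_M(y_n)/h_n=-\lambda<0$. We fix $m$, $C$ and a metric with $I(Y_{\mathbb{C}},\dots,Y_{\mathbb{C}})>0$.

\smallskip
\emph{Step 1: Spreading out.}
We embed $W$ in $\mathbb{P}^N$ by a line bundle $H$ such that $H-f^*L$ and $H\pm M$ are globally generated. We choose coordinates $z_0,\dots,z_N$ over $\Qb$ such that $\pi=(z_0:\dots:z_u)$ is a finite surjective morphism $Y\to\mathbb{P}^u_F$.

There are a finitely generated $\Qb$-algebra $R\subseteq F$, with $T=\operatorname{Spec}R$, and a subvariety $\mathcal{Y}\subseteq W\times T$ with $\mathcal{Y}\times_TF=Y$. After enlarging $R$ we may assume the following. The variety $T$ is smooth, and $\mathcal{Y}\to T$ is flat with geometrically integral fibres $Y_t$. There is a resolution of $\mathcal{Y}$ which is smooth and projective over $T$ and birational on each fibre. Each $z_j$ satisfies on $\mathcal{Y}$ a monic homogeneous equation over $R[z_0,\dots,z_u]$.

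The inclusion $R\subseteq\mathbb{C}$ is a point $t_0\in T(\mathbb{C})$. The function $I(Y_{t_1},\dots,Y_{t_m})$ is continuous on $T(\mathbb{C})^m$, because of the simultaneous resolution and the continuity of $\Phi$. It is positive at $(t_0,\dots,t_0)$. So it takes a value $\nu>0$ at some point lying over the generic point of $T^m$. By Lemma \ref{lem_volume} and the semicontinuity of $h^0$,
\begin{align}\label{equ_big}
\vol\Bigl(\prod_iY_{t_i},\mathcal{M}_a\Bigr)\ge\nu\prod_ia_i^{2u}\qquad\text{for all }a\text{ and all }(t_i)\in T(\Qb)^m.
\end{align}

The inclusion $R\subseteq{}^*\Qb$ is represented by a sequence of points $t(n)\in T(\Qb)$. We fix an affine embedding of $T$ and set $\tau_n=1+h(t(n))$. Then $\lim\tau_n/h_n=0$. Let $U\subseteq\mathcal{Y}\cap\{z_0\ne0\}$ be a dense affine open set on which $(z_1/z_0,\dots,z_u/z_0)$ defines an \'etale morphism to $\mathbb{A}^u\times T$. By the definition of the locus, $w_n=(y_n,t(n))$ lies in $U$ for almost all $n$. The coordinates of $U$ are rational functions in those of $W$ and $T$, so $\lim h_U(w_n)/h_n<\infty$.

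\smallskip
\emph{Step 2: Choice of the points.}
Let $\delta>0$ be small. It will be specified at the end. The sequence $f(y_n)/\sqrt{h_n}$ is bounded for almost all $n$, so it has a limit $\gamma_\infty$ in the finite-dimensional space $\Gamma\otimes\mathbb{R}$. For a constant $c_0$ and almost all $n$ we have $w_n\in U$ and
$$\tau_n\le\delta h_n,\quad 1+h_U(w_n)\le c_0h_n,\quad h_M(y_n)\le-\tfrac34\lambda h_n,\quad\Bigl|\frac{f(y_n)}{\sqrt{h_n}}-\gamma_\infty\Bigr|^2\le\frac{\lambda}{8Cm^2}.$$
We choose such indices $n_1,\dots,n_m$, and we set $\mathbf{Y}=\prod_iY_{t(n_i)}$ and $\mathbf{y}=(y_{n_i})_i$. For a large real number $\Xi$ let $a_i=\lfloor(\Xi/h_{n_i})^{1/2}\rfloor$, $d_i=a_i^2$ and $|d|=\sum_id_i$.

We equip $H$ with the metrics $|\cdot|_v/\max_j|z_j|_v$, the bundle $M$ with an adelic metric defining $h_M$, and $L$ with its canonical adelic metric. This induces a metric on $\mathcal{M}_a$ with
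$$h_{\mathcal{M}_a}(\mathbf{y})=\sum_id_ih_M(y_{n_i})+C\sum_{i<j}\bigl|a_if(y_{n_i})-a_jf(y_{n_j})\bigr|^2.$$
As $\Xi\to\infty$, this number divided by $\Xi$ has a limit which is at most $-\frac34m\lambda+\frac14\lambda<-\lambda$. We fix $\Xi$ so large that
\begin{align}\label{equ_choices}
h_{\mathcal{M}_a}(\mathbf{y})\le-\lambda\Xi,\qquad\tfrac12\Xi\le d_ih_{n_i}\le\Xi.
\end{align}
The number $\tau=\sum_id_i\tau_{n_i}$ then satisfies
\begin{align}\label{equ_tau}
|d|\le\tau\le m\delta\,\Xi.
\end{align}
Let $K$ be a number field over which all objects are defined. The constants $c_1,c_2,\dots$ below are positive and independent of $\delta$, of the $n_i$, of $\Xi$, of $K$ and of the integer $k$.

\smallskip
\emph{Step 3: A small section.}
Set $\mathcal{N}=\sum_id_iH_i$ and $b=1+2C(m-1)$. The parallelogram law for $L$ is an isometry for the canonical metrics, and it gives
\begin{align*}
b\mathcal{N}-\mathcal{M}_a=\sum_id_i(H-M)_i&+2C(m-1)\sum_id_i(H-f^*L)_i\\
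&+C\sum_{i<j}(a_if_i+a_jf_j)^*L.
\end{align*}
We fix generating sections of $H-M$, $H-f^*L$ and $L$, and we multiply the appropriate pure powers of their pullbacks. This yields generating sections $q_1,\dots,q_l$ of $b\mathcal{N}-\mathcal{M}_a$, with $l$ independent of $a$, such that
\begin{align}\label{equ_generators}
\Bigl|\log\max_j\|q_j\|_v\Bigr|\le\kappa_v|d|\quad\text{on }W^m(\mathbb{C}_v).
\end{align}
Here $0\le\kappa_v\le c_1$ and $\sum_v\kappa_v\le c_1$.

For large $k$ the space $V_k=H^0(\mathbf{Y},kb\mathcal{N})$ has a basis of monomials in the coordinates, and $\dim V_k\le c_2k^{mu}\prod_id_i^u$. Consider the $K$-linear map
$$\Delta\colon V_k^l\to\bigoplus_{i,j}H^0\bigl(\mathbf{Y},k(2b\mathcal{N}-\mathcal{M}_a)\bigr),\qquad(p_j)_j\mapsto(p_iq_j^k-p_jq_i^k)_{i,j}.$$
Its kernel consists of the tuples $(sq_j^k)_j$ with $s\in H^0(\mathbf{Y},k\mathcal{M}_a)$. Write $\rho=\dim V_k^l$ and $\rho_0=\dim\ker\Delta$. By (\ref{equ_big}) we have $\rho\le c_3\rho_0$ for infinitely many $k$. We take such a $k$, large with respect to all previous choices.

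Call a tuple \emph{integral} if its coefficients in the monomial basis lie in $\mathcal{O}_K$. Let $\|\cdot\|_\infty$ be the maximum of the supremum norms on $\mathbf{Y}$, taken over all components and all archimedean places. We claim that
\begin{align}\label{equ_gap}
\|\Delta(p)\|_\infty\ge e^{-c_4k\tau}\quad\text{if }p\text{ is integral and }\Delta(p)\ne0.
\end{align}
Indeed, consider the points $z\in\mathbf{Y}$ whose images in $(\mathbb{P}^u)^m$ have roots of unity as coordinates. They are Zariski dense, and the monic equations of Step 1 give $h_{\mathcal{N}}(z)=O(\tau)$. As $h_{\mathcal{M}_a}\ge-h_{\mathcal{N}}-O(|d|)$, we get $h_{2b\mathcal{N}-\mathcal{M}_a}(z)\le O(\tau)$. We evaluate a non-zero component of $\Delta(p)$ at such a point where it does not vanish. Its norm at a finite place $v$ is at most $e^{k\kappa_v|d|}$, so the product formula proves (\ref{equ_gap}).

Now take the $(P+1)^{[K:\mathbb{Q}]\rho}$ integral tuples whose coefficients have coordinates in $\{0,\dots,P\}$ with respect to a basis of $\mathcal{O}_K$. As $k$ is large, they have norm at most $Pe^{k}$, and their images have norm at most $2Pe^{k+c_1k\tau}$. The images lie in a real vector space of dimension $[K:\mathbb{Q}](\rho-\rho_0)$. By (\ref{equ_gap}) and a comparison of volumes, there are at most $(Pe^{c_5k\tau})^{[K:\mathbb{Q}](\rho-\rho_0)}$ different images. For $P=\lceil e^{c_3c_5k\tau}\rceil$ two of the tuples have the same image. Their difference gives a section $s\neq0$ of $k\mathcal{M}_a$ on $\mathbf{Y}$ such that the sections $p_j=sq_j^k$ satisfy
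\begin{align}\label{equ_small}
\sum_v\log\max_j\|p_j\|_{v,\sup}\le c_6k\tau.
\end{align}

\smallskip
\emph{Step 4: The index is large.}
The functions $z_1/z_0,\dots,z_u/z_0$ on the factors are local coordinates of $\mathbf{Y}$ at $\mathbf{y}$. Among the multi-indices occurring in the Taylor expansion of $s$ at $\mathbf{y}$, let $\beta$ minimize
$$\iota=\sum_i\frac{|\beta_i|}{kd_i}.$$
By minimality, the coefficient $\partial^\beta s(\mathbf{y})$ is a well-defined non-zero element of the fibre of $k\mathcal{M}_a$, and $\partial^\beta p_j(\mathbf{y})=\partial^\beta s(\mathbf{y})\,q_j(\mathbf{y})^k$ for all $j$.

We apply Lemma \ref{lem_polydisc} to the points $w_{n_i}$ and the functions $\phi_j=z_j/z_0$, and we obtain radii $r_{i,v}$. On the polydiscs, $\max_j|z_j/z_0|_v$ is at most $e_v$ times its value at the centre, where $e_v=2$ for archimedean $v$ and $e_v=1$ otherwise. Cauchy's inequality gives
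$$\|\partial^\beta p_j(\mathbf{y})\|_v\le\|p_j\|_{v,\sup}\cdot e_v^{kb|d|}\prod_ir_{i,v}^{-|\beta_i|}.$$
At each place we choose $j$ with $\|q_j(\mathbf{y})\|_v$ maximal. Summing over $v$ and using (\ref{equ_generators}) and (\ref{equ_small}), we get
$$-kh_{\mathcal{M}_a}(\mathbf{y})=\sum_v\log\|\partial^\beta s(\mathbf{y})\|_v\le c_7k\tau+c_7\sum_i|\beta_i|h_{n_i}.$$
By (\ref{equ_choices}) and (\ref{equ_tau}) this implies $\lambda\le c_7m\delta+c_7\iota$. We require $\delta\le\lambda/(2c_7m)$. Then $\iota\ge\lambda/(2c_7)$.

\smallskip
\emph{Step 5: The contradiction.}
The finite morphism $\pi^m\colon\mathbf{Y}\to(\mathbb{P}^u)^m$ has degree $D=(\deg Y)^m$. Let $G$ be the norm of some $p_j\ne0$ under this morphism. It is a non-zero form of degrees $\delta_i=kbDd_i$. Its value at a general point is the product of the values of $p_j$ at the $D$ preimages, whose coordinates are bounded by means of the monic equations of Step 1. Estimating the coefficients of $G$ by its supremum on the unit polydisc, we deduce from (\ref{equ_small}) that $h(G)\le c_8k\tau$. The characteristic polynomial of $p_j$ shows that $p_j$ divides the pullback of $G$. Since $\pi^m$ is \'etale at $\mathbf{y}$, the index of $G$ at $\pi^m(\mathbf{y})$ is at least $\sigma=\lambda/(2c_7bD)$.

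Let $c_*=c_*(m,u,\sigma)$. If $h_{n_{i+1}}\ge2c_*h_{n_i}$ for all $i<m$, then Theorem \ref{thm_product} applies. It yields an $i$ and a form $G_0\ne0$ of degree at most $c_*$ which vanishes at $\pi(y_{n_i})$ and satisfies $d_ih(G_0)\le c_9\tau$. By (\ref{equ_choices}) and (\ref{equ_tau}),
\begin{align}\label{equ_G0}
h(G_0)\le2mc_9\,\delta\,h_{n_i}.
\end{align}

On the other hand, there is a $\delta_0>0$ such that, for almost all $n$, no non-zero form of degree at most $c_*$ and height at most $\delta_0h_n$ vanishes at $\pi(y_n)$. Otherwise forms of nearly minimal height would define a non-zero form over $F$ vanishing at $\pi(y)$, which is impossible as $\pi(Y)=\mathbb{P}^u_F$. None of $c_7$, $c_9$, $c_*$ and $\delta_0$ depends on $\delta$. So we may first take $\delta<\delta_0/(2mc_9)$, and then choose indices $n_i$ which have this last property, satisfy the conditions of Step 2, and have $h_{n_{i+1}}\ge2c_*h_{n_i}$. This contradicts (\ref{equ_G0}).
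\end{proof}

\section{Proof of the main results}\label{sec_proofs}
We first prove a version of Theorem \ref{thm_sheaves} for sequences. Let $\gamma_n\in\Gamma$ be a sequence with $h_n=\hh(\gamma_n)\to\infty$, and let $F$ be the corresponding field. We define
$$\alpha(N)=\lim q_N(\gamma_n)/h_n.$$
Effective divisors on $A$ are nef, and $q_N\ge0$ for nef $N$. So $\alpha$ is a movable class.

\begin{Lem}\label{lem_coset}
The locus of $(\gamma_n)$ is a coset $b+B_F$, where $B\subseteq A$ is a non-zero abelian subvariety and $b\in A(F)$.
\end{Lem}
\begin{proof}
Let $B$ be the identity component of the stabilizer of the locus. Like every abelian subvariety of $A_F$, it is defined over $\Qb$. Let $\gamma_n'$ be the image of $\gamma_n$ in $A/B$. The locus $X'$ of $(\gamma'_n)$ has finite stabilizer. If $\dim X'\ge1$, then Lemma \ref{lem_stabilizer} and Proposition \ref{pro_vojta}, applied to $A/B$, show that $\lim h(\gamma_n')/h_n\le0$. This means that $X'$ is a point, a contradiction. So $X'$ is a point and the locus of $(\gamma_n)$ is a coset of $B$. Finally, $B\ne0$ because $\hh(\gamma_n)/h_n=1$.
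\end{proof}

\begin{Pro}\label{pro_sequence}
Assume that $(\gamma_n)$ is generic in $A$. Let $\mathcal{E}\ne0$ be a torsion-free coherent sheaf on $A$, and let $y_n\in\mathbb{P}(\mathcal{E})(\Qb)$ lie above $\gamma_n$. Then
$$\lim h_{\mathcal{O}(1)}(y_n)/h_n\ge\mu_\alpha^{\min}(\mathcal{E}).$$
\end{Pro}
\begin{proof}
Almost all $y_n$ lie on the component $W$ of $\mathbb{P}(\mathcal{E})$ which dominates $A$. Let $f\colon W\to A$ be the projection. For suitable $j,l\ge1$ the bundle $H=l(\mathcal{O}(1)+jf^*L)$ is very ample. We may assume that the limit in the proposition is not $+\infty$, so that $\lim h_H(y_n)/h_n<\infty$. Let $Y$ be the locus of $(y_n)$. By Lemma \ref{lem_coset} we have $f(Y)=X=b+B_F$.

Write $b=(b_n)$. Then $\gamma_n-b_n\in B(\Qb)$ for almost all $n$, and $\lim\hh(b_n)/h_n=0$. So $\alpha_B(N)=\lim q_N(\gamma_n-b_n)/h_n$ defines a movable class on $B$ with $\alpha(N)=\alpha_B(N|_B)$ for $N\in\NS(A)_{\mathbb{Q}}$. By Poincar\'e reducibility, the restriction $\NS(A)_{\mathbb{Q}}\to\NS(B)_{\mathbb{Q}}$ is surjective. Choose $N$ with $N|_B=c(Y,H)$. For rational $\eta>0$, Propositions \ref{pro_average} and \ref{pro_vojta}, applied to $H-f^*(N-\eta L)$, give $\lim h_H(y_n)/h_n\ge\alpha(N)-\eta$. Letting $\eta\to0$ and returning to $\mathcal{O}(1)$, we obtain
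$$\lim h_{\mathcal{O}(1)}(y_n)/h_n\ge\alpha_B\bigl(c(Y,\mathcal{O}(1))\bigr).$$

It remains to bound the right-hand side, and for this we extend scalars to $\mathbb{C}$. As $(\gamma_n)$ is generic, the image of $b$ lies over the generic point of $A/B$. Thus $X$ is a base change of the generic fibre of $A\to A/B$, and $\mathcal{E}|_X$ is torsion-free. For large $k$ the sheaf $f_*\mathcal{O}_Y(k)$ is a torsion-free quotient of $\operatorname{Sym}^k(\mathcal{E}|_X)$. So (\ref{equ_km}) and (\ref{equ_tensor}) give
$$\alpha_B\bigl(c(Y,\mathcal{O}(1))\bigr)\ge\mu_{\alpha_B}^{\min}(\mathcal{E}|_X).$$
The group $\NS(X)_{\mathbb{Q}}$ is spanned by classes from $A$. As explained in Section \ref{sec_heights}, the last Harder--Narasimhan quotient of $\mathcal{E}|_X$ is therefore defined over the function field of $A/B$. It extends to a torsion-free quotient $\mathcal{Q}$ of $\mathcal{E}$, and
$$\mu_{\alpha_B}^{\min}(\mathcal{E}|_X)=\mu_\alpha(\mathcal{Q})\ge\mu_\alpha^{\min}(\mathcal{E}).\qedhere$$
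\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sheaves}]
Suppose that the theorem fails. As $A$ has only countably many closed subsets, there are a generic sequence $\gamma_n\in\Gamma$ and points $y_n$ above $\gamma_n$ with
$$h_{\mathcal{O}(1)}(y_n)<\mu_{\gamma_n}^{\min}(\mathcal{E})-\varepsilon\hh(\gamma_n)-n.$$
Since $h_{\mathcal{O}(1)}(y_n)\ge-O(1+\hh(\gamma_n))$ and $\mu_{\gamma_n}^{\min}(\mathcal{E})\le O(\hh(\gamma_n))$, we have $h_n=\hh(\gamma_n)\to\infty$. Let $\mathcal{Q}$ be a quotient with $\mu_\alpha(\mathcal{Q})=\mu_\alpha^{\min}(\mathcal{E})$. From $\mu_{\gamma_n}^{\min}(\mathcal{E})\le q_{\det\mathcal{Q}}(\gamma_n)/\rk\mathcal{Q}$ we get
$$\lim h_{\mathcal{O}(1)}(y_n)/h_n\le\mu_\alpha^{\min}(\mathcal{E})-\varepsilon.$$
This contradicts Proposition \ref{pro_sequence}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_translates}]
We first show that there are $Z\subsetneq X$ and $r_0$ such that the inequality holds for $x\notin Z$ and $|\gamma|\ge r_0$. Otherwise, by (\ref{equ_translate}), there are a generic sequence $x_n\in X(\Qb)$ and points $\gamma_n\in\Gamma$ with $h_n=\hh(\gamma_n)\to\infty$ and
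\begin{align}\label{equ_failure}
\lim\hh(x_n-\gamma_n)/h_n\le\alpha(N_X)-\varepsilon.
\end{align}
Let $f\colon X\times A\to A$ be the projection. By (\ref{equ_km}) there is a $k$ with $\mu_\alpha(f_*(kD_X))>k(\alpha(N_X)-\varepsilon)$. The first step $\mathcal{E}$ of the Harder--Narasimhan filtration of $f_*(kD_X)$ then satisfies
$$\mu_\alpha^{\min}(\mathcal{E})>k(\alpha(N_X)-\varepsilon).$$

The image of $f^*\mathcal{E}\to kD_X$ is $\mathcal{I}\cdot kD_X$ for a non-zero ideal sheaf $\mathcal{I}$, with zero set $Z_0$. The blow-up of $\mathcal{I}$ maps to $\mathbb{P}(\mathcal{E})$ over $A$, and $\mathcal{O}(1)$ pulls back to $kD_X$ minus the exceptional divisor. So every point $(x,\gamma)\notin Z_0$ gives a point $y\in\mathbb{P}(\mathcal{E})$ above $\gamma$ with
$$h_{\mathcal{O}(1)}(y)\le k\,\hh(x-\gamma)+O(1).$$
For large $n$ the set $\{x_n\}\times A$ is not contained in $Z_0$. Adding torsion points to the $\gamma_n$ changes neither $\alpha$ nor (\ref{equ_failure}). As torsion points are Zariski dense, we can thus arrange that $(x_n,\gamma_n)\notin Z_0$ and that $(\gamma_n)$ is generic. Now Proposition \ref{pro_sequence} contradicts (\ref{equ_failure}).

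It remains to treat $|\gamma|\le r_0$. Let $e(\gamma)=\sup_{Z\subsetneq X}\inf_{x\in X\setminus Z}|x-\gamma|$. This function is $1$-Lipschitz, and by (\ref{equ_zhang}) it is finite with $e(\gamma)^2\ge\hh(X-\gamma)$. For $\delta>0$ choose a finite $\delta$-net $(\gamma_j)$ in $\{\gamma\in\Gamma\mid|\gamma|\le r_0\}$. Outside a proper closed subset of $X$ we have $|x-\gamma_j|\ge e(\gamma_j)-\delta$ for all $j$. For such $x$ and all $|\gamma|\le r_0$ we get $|x-\gamma|\ge e(\gamma)-3\delta$, and hence
$$\hh(x-\gamma)\ge\hh(X-\gamma)-6\delta\,(e(0)+r_0).$$
For small $\delta$ this completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_angle}]
We compute $N_X$ by (\ref{equ_mean}), using the pullback $\omega$ of $\theta$ under $(x,\gamma)\mapsto x-\gamma$. Then $S(x,\gamma)(\xi)$ is the squared distance from $\xi$ to $T_xX$, which has trace $g-d$. If $A$ has Picard number one, this forces
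$$N_X=\Bigl(1-\frac dg\Bigr)L,$$
and the analogous formula holds for every subvariety of $X$. For a curve in its Jacobian, the expectation is taken with respect to the Arakelov measure $\frac{i}{2g}\sum_j\omega_j\wedge\overline{\omega}_j$, where $(\omega_j)$ is an orthonormal basis of holomorphic one-forms. The relations $\frac i2\int_X\omega_j\wedge\overline{\omega}_k=\delta_{jk}$ say that the orthogonal projector onto $T_xX$ has mean $\frac1g\operatorname{id}$. So the same formula holds.

Fix $\kappa>d/g$. By Theorem \ref{thm_translates} and (\ref{equ_translate}), there are $Z\subsetneq X$ and $c$ with
$$|x-\gamma|^2\ge(1-\kappa)|\gamma|^2-c$$
for all $x\notin Z$ and $\gamma\in\Gamma$. By density this also holds for $\gamma\in\Gamma\otimes\mathbb{R}$. Let $p$ be the orthogonal projection of $x$ to $\Gamma\otimes\mathbb{R}$. The choice $\gamma=p/\kappa$ gives $|p|^2\le\kappa(|x|^2+c)$. The positive-dimensional components of $Z$ are treated by induction on the dimension, and there are none if $X$ is a curve. So the upper limit is at most $d/g$.

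Conversely, let $\gamma\in\Gamma$ with $|\gamma|\to\infty$. By (\ref{equ_zhang}) and (\ref{equ_translate}) there are points $x\in X(\Qb)$ with $|x-\gamma|^2\le(1-d/g+o(1))|\gamma|^2$. Then $|x|\to\infty$ and $\sin^2\angle(x,\gamma)\le1-d/g+o(1)$. So the upper limit is at least $d/g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_gcd}]
(i) We apply Theorem \ref{thm_sheaves} to the ideal sheaf $\mathcal{I}_V$. It is its own only non-zero torsion-free quotient, and its determinant is trivial. So $\mu_\gamma^{\min}(\mathcal{I}_V)=0$. The blow-up of $V$ is a closed subscheme of $\mathbb{P}(\mathcal{I}_V)$ on which $\mathcal{O}(1)$ is the negative of the exceptional divisor. This proves (i).

(ii) Take $A=E_1\times E_2$ and $V=\{0\}$. The logarithm of the greatest common divisor is at most $2h_V(nP,nQ)+O(1)$, see \cite{Sil05}. By the Mordell--Lang theorem \cite{Fal94}, a proper closed subset of $A$ contains only finitely many multiples of $(P,Q)$. So (ii) follows from (i).

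(iii) After enlarging $K$, there is a birational map $f\colon W\dashrightarrow A$ over $K$. It is a morphism because $W$ is smooth. The canonical divisor of $W$ is effective and lies over a closed subset $V\subseteq A$ of codimension at least two. Hence $h_{K_W}(y)\le c\,h_V(f(y))+O(1)$ outside $f^{-1}(V)$, for some constant $c$. This term is bounded by (i) with $\Gamma=A(K)$. Further, $D\le f^*D'$ for some effective divisor $D'$ on $A$. Faltings' approximation theorem \cite[Theorem 2]{Fal91} states that $m_{D',S}(\gamma)\le\varepsilon\hh(\gamma)+O(1)$ for $\gamma\in A(K)$ outside $D'$. As $\hh(f(y))=O(1+|h_H(y)|)$ and $\varepsilon$ is arbitrary, (iii) follows.
\end{proof}

\end{document}
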